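\documentclass[a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\K}{\mathcal{K}}

\title{Superrigidity of smooth cocycles over boundary actions\\ of cocompact lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

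\begin{document}
\maketitle

\begin{abstract}
We classify the smooth cocycles over the action of a cocompact lattice on a real flag manifold $G/Q$. If the semisimple group $G$ has no compact factor and no factor locally isomorphic to $\SL(2,\R)$, then every such cocycle with values in a real linear algebraic group extends to a finite dimensional Lie group which maps onto $G$. The real rank may be one, and no smallness or bunching is assumed. The proof is based on complex analysis on the complexified flag manifold. As an application we describe all flat partial connections along the weak stable foliation of a closed locally symmetric space of negative curvature and dimension at least three. For hyperbolic surfaces the description fails, because of cohomology classes computed by Maruhashi and Tsutaya.
\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{What is proved in this paper}
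Let $\Sigma$ be a closed locally symmetric space of negative curvature and $\F$ be the weak stable foliation of its geodesic flow. For a surface, Matsumoto and Mitsumatsu \cite{MM} determined $H^1(\F;\R)$. Maruhashi and Tsutaya \cite{MT} determined $H^*(\F;\C_\lambda)$ for every character $\C_\lambda$ of the affine Lie algebra. The coefficients in these computations are particular flat partial connections along $\F$, and the first cohomology classifies extensions of one of them by another. Our aim is to solve the nonabelian problem, that is, to find all flat partial connections along $\F$.

Such a connection is the same as a vector bundle on the sphere at infinity with an action of $\pi_1(\Sigma)$. In this form the problem makes sense in any rank. Let $G$ be a connected, simply connected semisimple Lie group without compact factors, $\Gamma\subset G$ be a cocompact lattice, $P$ be a minimal parabolic subgroup and $S=G/P$. A \emph{$\Gamma$-bundle} is a $C^\infty$ complex vector bundle on $S$ to which the action of $\Gamma$ is lifted. On a trivial bundle, a lift is just a $C^\infty$ cocycle $\Gamma\times S\to\GL(k,\C)$. There are two obvious sources of $\Gamma$-bundles: representations of $\Gamma$, and homogeneous bundles $G\times_PW$. We will show that they account for everything under the condition
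\begin{equation}\label{star}
\text{no simple ideal of $\mf{g}$ is isomorphic to $\mf{sl}(2,\R)$.}\tag{$*$}
\end{equation}

\begin{thm}\label{main}
Assume \eqref{star} and let $E$ be a $\Gamma$-bundle. Then there exist a $C^\infty$ action of $G$ on $E$ by vector bundle automorphisms, covering the action on $S$, and a finite dimensional $G$-stable unital subalgebra $R\subset C^\infty(S,\End E)$ with the following property. Each $\gamma\in\Gamma$ acts on $E$ as
\[
u(\gamma)\circ\gamma_G\qquad\text{for some }u(\gamma)\in R^\times,
\]
where $\gamma_G$ denotes the action of $\gamma$ as an element of $G$. Thus the action of $\Gamma$ factors through the Lie group $R^\times\rtimes G$.
\end{thm}

\begin{thm}\label{factors}
Assume \eqref{star}. Every $\Gamma$-bundle has a filtration by $\Gamma$-invariant subbundles whose successive quotients are of the form $V\otimes(G\times_PW)$, where $V$ and $W$ are irreducible finite dimensional representations of $\Gamma$ and $P$.
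\end{thm}

\begin{thm}\label{principal}
Assume \eqref{star}. Let $Q\subset G$ be a parabolic subgroup and $H$ be a real linear algebraic group. Let $\mathcal{B}\to G/Q$ be a $C^\infty$ principal $H$-bundle to which the action of $\Gamma$ is lifted. Then there exist a Lie group $\mathcal{G}$, a surjective homomorphism $q\colon\mathcal{G}\to G$ and a lift $\Gamma\to\mathcal{G}$ of the inclusion, such that the action of $\Gamma$ extends to a $C^\infty$ action of $\mathcal{G}$ by automorphisms of $\mathcal{B}$ covering $q$.
\end{thm}

In Theorem \ref{principal} we get $\mathcal{B}\simeq\mathcal{G}\times_{q^{-1}(Q)}H$. So every $C^\infty$ cocycle $\Gamma\times G/Q\to H$ is determined, up to a $C^\infty$ change of gauge, by two homomorphisms $\Gamma\to\mathcal{G}$ and $q^{-1}(Q)\to H$.

Zimmer's cocycle superrigidity theorem \cite{Zi} requires higher rank and a finite invariant measure. Here there is no invariant measure. Moreover the theorems apply to $\mathrm{SO}(m,1)$ for $m\geq3$ and to $\mathrm{SU}(m,1)$ for $m\geq2$, whose lattices need not be superrigid. Regularity is essential, since in rank one the H\"older cocycles with values in $\R$ already have infinite dimensional cohomology; see Ledrappier \cite{Le}.

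The closest earlier results that we know concern abelian cocycles. Besides \cite{MM,MT}, Kononenko \cite{Ko} found the smooth ones over boundary actions of cocompact lattices in split groups of higher rank. Bunke and Olbrich \cite{BO} studied the cohomology of rank one lattices with coefficients in principal series. For surfaces, Bruggeman, Lewis and Zagier \cite{BLZ} related Maass forms to smooth and analytic cocycles. Noncommutative cocycles close to the identity, over Cartan actions on quotients of $\SL(n,\R)$ and $\SL(n,\C)$, were treated by Katok and Ni\c{t}ic\u{a} \cite{KN}. The rigidity of the boundary action itself is a different question; see Ghys \cite{Gh}, Kanai \cite{Ka}, Katok--Spatzier \cite{KS} and Brown--Rodriguez Hertz--Wang \cite{BRW}. We do not treat non-cocompact lattices.

\subsection{How to prove the theorems}
Let $Y$ be the complexification of $S$ and $C\subset Y$ be the big cell. We work on
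\[
\W=\{(g,z)\in G\times Y\mid g^{-1}z\in C\}.
\]
In Section \ref{complexify} we extend a $\Gamma$-bundle $E$ to a bundle on $\W$ which is holomorphic in $z$ and flat in $g$. An approximate extension is corrected by a flow which contracts $C$ to a real point. The removal of infinitely flat errors by a contraction goes back to Sternberg \cite{St}.

We would like to descend this bundle to $Y$, as in Ward's twistor construction \cite{Wa}. The obstruction is the monodromy around the components of $Y\setminus C$. The main step, in Section \ref{monodromy}, shows that each of these monodromies extends to a global parallel automorphism. This is a Hartogs phenomenon, and it needs \eqref{star}.

In Section \ref{action} we remove the monodromy by a twist and obtain an algebraic vector bundle on $Y$. The Zariski density of $\Gamma$ then makes this bundle homogeneous. Theorems \ref{factors} and \ref{principal} are deduced in Section \ref{consequences}.

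\subsection{An application}
Let $\dim\Sigma\geq3$. By Theorem \ref{factors}, an irreducible flat partial connection along $\F$ comes from a representation of the lattice and a connection with constant coefficients. The opposite happens for surfaces. We will see that the classes in $H^1(\F;\C_\lambda)$ attached in \cite{MT} to large Laplace eigenvalues violate the conclusion of Theorem \ref{main}. Both statements are in Section \ref{application}. So among the noncompact simple Lie algebras, $\mf{sl}(2,\R)$ is the only exception to Theorem \ref{main}.

\subsection{Conventions and notation}
\begin{itemize}
\item Vector bundles are complex, of finite rank and $C^\infty$ unless otherwise stated.
\item A bundle on $S$ with a $C^\infty$ lift of the action of $G$ is called homogeneous. It is isomorphic to $G\times_PW$, where $W$ is the fibre at the base point.
\item Taking $G$ simply connected loses nothing, since lattices and cocycles can be pulled back to the universal cover. The centre of $G$ may be infinite.
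\end{itemize}

\section{Notation around flag manifolds}
\subsection{The real and the complex flag manifold}
Write $P=MAN^-$, and let $N$ be the unipotent group opposite to $N^-$. Let $G_\C$ be the simply connected complex group with Lie algebra $\mf{g}\otimes\C$. We have a homomorphism $G\to G_\C$. The image of $\Gamma$ is Zariski dense by Borel's theorem \cite{Bo}.

Put $Y=G_\C/P_\C$, with base point $o$, and $n=\dim_\C Y$. Then $S=Go$ is a totally real submanifold of dimension $n$, fixed by the complex conjugation of $Y$. The group $G$ has finitely many orbits on $Y$ by Wolf \cite{Wo}, so the union of the open orbits is dense.

The exponential map identifies the big cell $C=N_\C o$ with $\C^n$ and $C\cap S=No$ with $\R^n$. Fix $H_0\in\mf{a}$ with $\alpha(H_0)\geq1$ for all positive roots $\alpha$. In coordinates adapted to the root spaces, $\exp(-tH_0)$ acts on $C$ diagonally, with eigenvalues at most $e^{-t}$ for $t\geq0$.

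Since $C$ is affine, $D=Y\setminus C$ is a hypersurface. Let $D_1,\dots,D_r$ be its irreducible components. Each of them is invariant under the connected group $M_\C A_\C N_\C$, which contains the image of $M$.

\subsection{Subgroups of real rank one}\label{rankone}
Let $\alpha$ be a simple restricted root. Put $\mf{n}_\alpha=\mf{g}_\alpha\oplus\mf{g}_{2\alpha}$, and let $\mf{u}_\alpha$ be the sum of the other positive root spaces. Together with its opposite, $\mf{n}_\alpha$ generates a simple Lie algebra $\mf{s}_\alpha$ of real rank one. Let $N_\alpha$, $U_\alpha$, $G_\alpha$ be the corresponding connected subgroups, and put
\[
Y_\alpha=G_{\alpha,\C}\,o,\qquad C_\alpha=N_{\alpha,\C}\,o,\qquad
\Omega_\alpha=U_{\alpha,\C}Y_\alpha\simeq U_{\alpha,\C}\times Y_\alpha.
\]
The set $\Omega_\alpha$ is open in $Y$. The projection $p_\alpha\colon\Omega_\alpha\to Y_\alpha$ is $G_\alpha$-equivariant and $C=p_\alpha^{-1}(C_\alpha)$.

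Each $D_j$ meets some $\Omega_\alpha$. Otherwise it would be a component of $Y\setminus\Omega_\alpha$ for every $\alpha$. It would then be invariant under all $G_{\alpha,\C}$, and hence under $G_\C$, which is impossible. When $D_j$ meets $\Omega_\alpha$, the intersection is the preimage of a component of $Y_\alpha\setminus C_\alpha$.

Let $w\in G_\alpha$ represent the nontrivial element of its Weyl group. The chart $\xi\mapsto w^{-1}\xi o$, $\xi\in N_{\alpha,\C}$, meets every component of $Y_\alpha\setminus C_\alpha$. Indeed a component missed by it would be invariant under two opposite parabolic subgroups of $G_{\alpha,\C}$.

Write $\mf{n}_\alpha=\mf{v}\oplus\mf{z}$, where $\mf{z}$ is the centre and $\mf{v}$ is $\mf{g}_\alpha$ or $0$. Put $d=\dim\mf{z}$. If $\mf{v}\neq0$, then $d\in\{1,3,7\}$. For suitable inner products, extended bilinearly, and $\xi=\exp(a+b)$ with $a\in\mf{v}_\C$, $b\in\mf{z}_\C$, we have
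\begin{equation}\label{sigma}
w^{-1}\xi o\in C\quad\Longleftrightarrow\quad\sigma(\xi):=(a\cdot a)^2+b\cdot b\neq0.
\end{equation}
To see this, recall that the complement of the big cell is the zero set of a matrix coefficient $f$ of an extreme vector in $\bigwedge^{\dim\mf{n}_\alpha}\mf{s}_{\alpha,\C}$. The explicit Bruhat decomposition in rank one \cite[Ch.~IX, Theorem 3.8]{He} says that a positive power of $f(w^{-1}\xi)$ is proportional to a positive power of $\sigma(\xi)$ for real $\xi$. Both are polynomials, so their complex zero sets agree.

\section{Preparation from complex analysis}
\subsection{Flat bundles on $\W$}
The map $(g,z)\mapsto(g,g^{-1}z)$ identifies $\W$ with $G\times C$. For an open set $O\subset C$, let $\W(O)$ be the part corresponding to $G\times O$. Put
\[
\W_\R=\W\cap(G\times S),\qquad\W_z=\{g\in G\mid g^{-1}z\in C\}.
\]
The lattice acts by $\gamma(g,z)=(\gamma g,\gamma z)$. The quotient is $Z\times C$, where $Z=\Gamma\backslash G$ is a closed manifold. If $h\in G$ preserves $C$, then $r_h(g,z)=(gh,z)$ preserves $\W$ and commutes with $\Gamma$.

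Consider the involutive subbundle $\D=(TG\otimes\C)\oplus T^{0,1}Y$ of the complexified tangent bundle of $G\times Y$. A \emph{$\D$-connection} is a partial connection which differentiates along $\D$. A \emph{flat bundle} is a vector bundle on $\W$ with a $\D$-connection of zero curvature.

A flat bundle has local parallel frames. In fact we can trivialize it locally along $G$ by parallel transport. The remaining $\bar\partial$-operator is then integrable and independent of $g$, so the theorem of Koszul--Malgrange \cite{KM} applies. In a parallel frame, parallel sections are holomorphic functions of $z$ alone. We will use the following consequences freely.
\begin{itemize}
\item Two parallel sections on a connected open set are equal if they agree on a nonempty open subset.
\item The restriction to $\{g\}\times gC$ is a holomorphic vector bundle.
\item Parallel transport along a path in $\W_z$ depends only on the homotopy class of the path, and is holomorphic in $z$.
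\end{itemize}

\subsection{An extension lemma}
\begin{dfn}
A \emph{cup} is a system of holomorphic coordinates $(\zeta_1,\zeta_2,\zeta')$ on an open subset of $C$, together with $\varepsilon>0$, such that the origin belongs to $S$ and the chart contains
\[
\hat\K=\{|\zeta_1|\leq\varepsilon,\ \zeta_2\in[0,\varepsilon],\ \zeta'=0\}.
\]
Its \emph{wall} $\K$ is the part of $\hat\K$ where $|\zeta_1|=\varepsilon$ or $\zeta_2=\varepsilon$. Its \emph{top} is the point $(0,\varepsilon,0)$.
\end{dfn}

\begin{lem}\label{hartogs}
Let $\V$ be a $\Gamma$-equivariant flat bundle, $O$ be a neighbourhood of the wall of a cup, and $s$ be a $\Gamma$-invariant parallel section of $\V$ on $\W(O)$. Then there is a $\Gamma$-invariant parallel section on the whole of $\W$ which equals $s$ on $\W(O'')$ for some neighbourhood $O''$ of the top.
\end{lem}

\begin{proof}
Choose a connected open neighbourhood $I$ of $[0,\varepsilon]\times\{0\}$ in the space of $(\zeta_2,\zeta')$, so small that $\{|\zeta_1|\leq\varepsilon\}\times I$ lies in the chart and $\{|\zeta_1|=\varepsilon\}\times I\subset O$. Put $O'=\{|\zeta_1|<\varepsilon\}\times I$.

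Fix $g$. The holomorphic bundle $\V|_{\{g\}\times gC}$ is trivial by Grauert \cite{Gr}, since $gC\simeq\C^n$. The Cauchy integral of $s$ over $|\zeta_1|=\varepsilon$ is therefore defined. It gives a holomorphic section $\hat s_g$ on $gO'$. This section equals $s$ on $gO''$, for a neighbourhood $O''$ of the top which does not depend on $g$. As $O'$ is connected, this property characterizes $\hat s_g$. Hence the resulting section $\hat s$ on $\W(O')$ is $\Gamma$-invariant.

Let $O_1\Subset O'$ be a connected open set containing the top. For $g'$ close to $g$, parallel transport along a short path carries $\hat s_g$ to $\hat s_{g'}$ near the top. By analytic continuation it does so on all of $gO_1$. Thus $\hat s$ is parallel.

The origin of the cup is $n_0o$ for some $n_0\in N$. The flow $r_{h_t}$ with $h_t=n_0\exp(tH_0)n_0^{-1}$ acts on $g^{-1}z$ by contracting $C$ to $n_0o$. Take a forward invariant neighbourhood $O_0\subset O'$ of $n_0o$. Every orbit in $\W$ eventually enters $\W(O_0)$. So parallel transport along the orbits extends $\hat s|_{\W(O_0)}$ to a $\Gamma$-invariant parallel section on $\W$. It agrees with $\hat s$ on the connected set $\W(O')$.
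\end{proof}

The same Cauchy integral, in the coordinates $z_1=\zeta_1$, $z_2=i(\zeta_2+\zeta_1^2)$, proves the classical fact that $\R^k\times\C^{n-k}$ is a removable singularity for holomorphic functions when $k\geq2$.

\subsection{Topology of $\W_z$}
Let $z$ lie in an open $G$-orbit. Then $g\mapsto g^{-1}z$ is a submersion $G\to Y$. So the preimage of the smooth part of $D$ is a submanifold of codimension $2$ in $G$. The preimage of the singular part is a finite union of submanifolds of codimension at least $4$.

A \emph{meridian of $D_j$} is a loop in $\W_z$ which bounds a small disc transverse to the preimage of a smooth point of $D$ lying on $D_j$, joined by a path to the base point. It is \emph{positive} if a local equation of $D_j$ has winding number $1$ along it. Since $G$ is simply connected, we obtain the following.

\begin{lem}\label{pione}
If $z$ lies in an open orbit, then $\W_z$ is connected and $\pi_1(\W_z)$ is generated by meridians.
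\end{lem}

For other $z$ the set $\W_z$ is nonempty, because $G$ is Zariski dense, but it can be disconnected.

\begin{lem}\label{connected}
Assume \eqref{star}. There is a closed set $Y_0\subset Y$ such that $\W_z$ is connected for $z\notin Y_0$, and $Y_0$ is a finite union of closed submanifolds, each locally biholomorphic to $\R^k\times\C^{n-k}\subset\C^n$ with $k\geq2$. In particular holomorphic functions extend across $Y_0$.
\end{lem}

\begin{proof}
The set $\Theta_{z,j}=\{g\in G_\C\mid g^{-1}z\in D_j\}$ is an irreducible hypersurface. If it is not stable under complex conjugation, its real points lie in $\Theta_{z,j}\cap\overline{\Theta_{z,j}}$. They then have real codimension at least $2$ in $G$. If this holds for all $j$, then $\W_z$ is connected.

We have $\Theta_{ho,j}=h\Theta_{o,j}$ for $h\in G_\C$. The left stabilizer $P_j$ of $\Theta_{o,j}$ is a proper subgroup containing $P_\C$. Write $\overline{D_j}=D_{j'}$, so that $\overline{P_j}=P_{j'}$. Suppose that $\Theta_{ho,j}$ is stable under conjugation, that is, $h\Theta_{o,j}=\bar h\Theta_{o,j'}$. Then $\bar h^{-1}h$ conjugates $P_j$ to $P_{j'}$. Both are parabolic subgroups containing $P_\C$, so $P_j=P_{j'}$ and $\bar h^{-1}h\in P_j$. Thus $P_j$ is defined over $\R$ and $hP_j$ is a real point of $G_\C/P_j$.

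Let $Y_0$ be the union, over those $j$ for which $P_j$ is defined over $\R$, of the preimages of the real loci of $G_\C/P_j$. For such $j$ we have $\dim_\C G_\C/P_j\geq2$ by \eqref{star}. So $Y_0$ has the required form. Holomorphic functions extend across its pieces one after another.
\end{proof}

\section{Complexification of a $\Gamma$-bundle}\label{complexify}
Put $\Phi_t=r_{\exp tH_0}$. This flow preserves $\W_\R$ and $\D$, and its generator $\hat H$ is a section of $\D$. We say that a smooth section on $\W$ is \emph{negligible} if it vanishes to infinite order along $\W_\R$.

\begin{lem}\label{decay}
Let $\tilde\Phi_t$ be a $\Gamma$-equivariant lift of the flow $\Phi_t$ to a $\Gamma$-equivariant vector bundle on $\W$. If $s$ is a $\Gamma$-invariant negligible section, then $\tilde\Phi_t^*s\to0$ as $t\to\infty$, faster than any exponential, in every $C^k$ norm on compact sets.
\end{lem}

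\begin{proof}
Let $\Delta\subset C$ be a closed polydisc about $o$. The compact set $Z\times\Delta$ is forward invariant. By the chain rule, the $C^k$ norms on this set of $\Phi_t$, of $\tilde\Phi_t$ and of its fibrewise inverse are $O(e^{c_kt})$ for some $c_k$. On the other hand $\Phi_t(Z\times\Delta)\subset Z\times e^{-t}\Delta$. On the latter set every derivative of $s$ is $O(e^{-Lt})$ for every $L$.
\end{proof}

A smooth function on $\C^n$ is \emph{almost holomorphic} if its $\bar\partial$ vanishes to infinite order on $\R^n$. Every smooth function on $\R^n$ has an almost holomorphic extension, also with smooth dependence on parameters. An almost holomorphic function which vanishes on $\R^n$ vanishes there to infinite order. See Melin--Sj\"ostrand \cite[\S1]{MS}.

Let $E$ be a $\Gamma$-bundle and $\mathrm{pr}_S\colon\W_\R\to S$ be the projection. The bundle $\mathrm{pr}_S^*E$ has a tautological flat connection along $G$.

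\begin{prop}\label{extendbundle}
There is a $\Gamma$-equivariant flat bundle $(\E,\nabla)$ on $\W$ whose restriction to $\W_\R$ is $\mathrm{pr}_S^*E$ with its tautological connection along $G$.
\end{prop}

\begin{proof}
The bundle $\mathrm{pr}_S^*E$ descends to $Z\times\R^n$, so it is isomorphic to the pullback of a bundle $E_0$ on $Z$. Let $\E$ be the pullback of $E_0$ to $\W$. A connection on $E_0$ pulls back to a $\D$-connection $\nabla^0$ on $\E$. On $\W_\R$ the tautological connection is $\nabla^0+\beta$, where $\beta$ is a section of $\mf{g}^*\otimes\End E_0$ over $Z\times\R^n$. Extend $\beta$ almost holomorphically to $Z\times\C^n$ and put $\nabla^1=\nabla^0+\beta$.

Take local coordinates $g_i$ on $G$ and a local frame of $E_0$. Then
\[
\nabla^1=d_G+\bar\partial_z+\sum_i\beta_i(g,z)\,dg_i,
\]
where the $\beta_i$ are almost holomorphic in $z$ along $S$. The components of the curvature $\kappa$ of $\nabla^1$ are
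\[
\bar\partial_z\beta_i\qquad\text{and}\qquad\partial_i\beta_k-\partial_k\beta_i+[\beta_i,\beta_k].
\]
The first are negligible. The second are almost holomorphic and vanish on $\W_\R$. Hence $\kappa$ is negligible.

Lift $\Phi_t$ to $\tilde\Phi_t$ by $\nabla^1$-parallel transport along $\hat H$. Then
\[
\frac{d}{dt}\tilde\Phi_t^*\nabla^1=\tilde\Phi_t^*(\iota_{\hat H}\kappa).
\]
By Lemma \ref{decay}, $\tilde\Phi_t^*\nabla^1$ converges in $C^\infty$ on compact sets to a $\Gamma$-invariant $\D$-connection $\nabla$. Its curvature is $\lim\tilde\Phi_t^*\kappa=0$. Since $\kappa$ vanishes on the invariant set $\W_\R$, we have $\nabla=\nabla^1$ there.
\end{proof}

\begin{lem}\label{extendsection}
Let $\V$ be a $\Gamma$-equivariant flat bundle. Every $\Gamma$-invariant smooth section $s$ on $\W_\R$ which is parallel along $G$ extends to a $\Gamma$-invariant parallel section on $\W$.
\end{lem}

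\begin{proof}
In a local parallel frame, $s$ is a function on an open subset of $S$. Extend it almost holomorphically. Any two such extensions differ by a negligible section. So a partition of unity on $Z\times C$ gives a $\Gamma$-invariant extension $\tilde s$ with $\nabla\tilde s$ negligible.

Lift $\Phi_t$ by parallel transport. The lift preserves $\nabla$, because $\nabla$ is flat. We have
\[
\frac{d}{dt}\tilde\Phi_t^*\tilde s=\tilde\Phi_t^*(\nabla_{\hat H}\tilde s),\qquad
\nabla\tilde\Phi_t^*\tilde s=\tilde\Phi_t^*\nabla\tilde s.
\]
By Lemma \ref{decay}, $\tilde\Phi_t^*\tilde s$ converges to a parallel section, which equals $s$ on $\W_\R$.
\end{proof}

\section{Computation of the monodromy}\label{monodromy}
In this section $\E$ is any $\Gamma$-equivariant flat bundle, and we assume \eqref{star}. We will prove the following.

\begin{prop}\label{central}
For each $j$ there is a $\Gamma$-invariant parallel section $T_j$ of $\End\E$ on $\W$ with the following property. For every $z$ in an open orbit, the monodromy along every positive meridian of $D_j$ in $\W_z$ equals $T_j$.
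\end{prop}

Fix $j$, and choose a simple root $\alpha$ such that $D_j$ meets $\Omega_\alpha$. We use the notation of Section \ref{rankone}. There are three cases: $d\geq2$, $\mf{s}_\alpha=\mf{su}(k+1,1)$ with $k\geq1$, and $\mf{s}_\alpha=\mf{sl}(2,\R)$. The first two are treated by a common argument.

\subsection{A general consideration}\label{general}
Let $X_j\subset N_{\alpha,\C}$ be the component of $\{\sigma=0\}$ corresponding to $D_j$. Call $\xi\in X_j$ \emph{transverse} if it is a smooth point of $\{\sigma=0\}$ at which the orbit $N_\alpha\xi$ is transverse to $X_j$. In the next two sections we will verify the following conditions.
\begin{itemize}
\item[(A)] The transverse points contain a connected dense subset of $X_j$.
\item[(B)] There are holomorphic coordinates $(\zeta_1,\zeta_2,\zeta')$ on $N_{\alpha,\C}$ centred at the identity, a point $\eta_0\in N_\alpha$ and a continuous family of loops $c_\xi$ in $N_\alpha$ based at $\eta_0$, indexed by $\xi\in\K$. Here $\K$ and $\hat\K$ are defined with $\varepsilon=1$. They satisfy:
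\begin{itemize}
\item $\sigma(\eta_0^{-1}\xi)\neq0$ for $\xi\in\hat\K$;
\item $\sigma(\eta^{-1}\xi)\neq0$ for $\xi\in\K$ and $\eta\in c_\xi$;
\item for $\xi=(0,1,0)$, the loop $c_\xi$ is a path to the boundary of a disc, a turn around that boundary, and the path back. On this disc $\eta\mapsto\eta^{-1}\xi$ meets $\{\sigma=0\}$ exactly once, transversally and at a smooth point lying on $X_j$.
\end{itemize}
\end{itemize}

\begin{lem}
Conditions {\rm (A)} and {\rm (B)} imply Proposition \ref{central} for $D_j$.
\end{lem}

\begin{proof}
The chart $(u,\xi)\mapsto uw^{-1}\eta_0^{-1}\xi o$, with $u\in U_{\alpha,\C}$, defines a cup in $C$. The coordinates of $u$ are added to $\zeta'$.

Suppose that $g^{-1}z=w^{-1}\eta_0^{-1}\xi o$ with $\xi\in\K$. By \eqref{sigma}, the loop
\[
gw^{-1}\eta_0^{-1}c_\xi w
\]
is based at $g$ and lies in $\W_z$. It stays in $\W_z$ when $g^{-1}z$ is moved slightly in $C$, and loops with nearby indices $\xi$ are homotopic. By compactness of $\K$, their monodromy defines a $\Gamma$-invariant parallel section of $\End\E$ on $\W(O)$, for a neighbourhood $O$ of the wall. Near the top these loops are meridians, and we orient them positively. Lemma \ref{hartogs} gives a $\Gamma$-invariant parallel section $T_j$ on $\W$ which equals their monodromy near the top.

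Let $D_j^*$ be the set of smooth points of $D$ on $D_j$ at which the $G$-orbit is transverse to $D$. It is open in $D_j$. It is connected by (A) and the equivariance of $p_\alpha$.

Take $(g_0,z_0)$ with $g_0^{-1}z_0\in D_j^*$. By the implicit function theorem, it has a neighbourhood in $G\times Y$ which meets $\W$ in a product
\[
(\text{punctured disc})\times(\text{ball})\times(\text{ball about }z_0),
\]
the last factor being the variable $z$. On this connected set, the monodromy around the puncture is a parallel section $\mu$ of $\End\E$. Either $\mu=T_j$ on the whole set or they agree on no open subset. So the condition $\mu=T_j$ is open and closed on the connected manifold $G\times D_j^*$. It holds somewhere by the construction of $T_j$, and hence everywhere.

Finally, every smooth point of $D$ on $D_j$ which lies in an open orbit belongs to $D_j^*$. The path to the base point does not matter, because $T_j$ is parallel.
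\end{proof}

\subsection{The case $d\geq2$}
The polynomial $\sigma$ is irreducible unless $\mf{v}=0$ and $d=2$. In that case its two factors are exchanged by the automorphism $b_2\mapsto-b_2$. So it suffices to check (B) for one component.

For central $\eta=\exp c$ we have $\sigma(\eta^{-1}\xi)=(a\cdot a)^2+(b-c)\cdot(b-c)$. The derivative at $c=0$ is $c\mapsto-2b\cdot c$. It maps $\R^d$ onto $\C$ unless $b\in\C\cdot\R^d$.

If $\mf{v}=0$, a nonzero $b$ with $b\cdot b=0$ is never in $\C\cdot\R^d$, and (A) follows. If $\mf{v}\neq0$, then $d\geq3$, so $\C\cdot\R^d$ has real codimension $d-1\geq2$ in $\C^d$. The map $\xi\mapsto b$ is a submersion on the connected dense subset $\{a\cdot a\neq0\}$ of $X_j$. So (A) follows again.

For (B), define $\zeta_1,\zeta_2$ by
\[
b_1=\zeta_1,\qquad b_2=i(\zeta_2+\zeta_1^2),
\]
and let $\zeta'$ consist of the other coordinates. We use the central elements $\eta=\exp(c_1,c_2,0,\dots,0)$, identified with $c=c_1+ic_2\in\C$. For $\xi\in\hat\K$ we have
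\[
\sigma(\eta^{-1}\xi)=(e-c)\,\overline{(e'-c)},\qquad e=b_1+ib_2,\quad e'=\bar b_1+i\bar b_2.
\]
Here $|e|,|e'|\leq3$ and
\[
e-e'=2i\im\zeta_1-2(\zeta_2+\re\zeta_1^2).
\]
On $\K$ this difference is never a nonnegative real number. So the closed horizontal ray from $e$ to the left misses $e'$.

Let $\eta_0$ be $c=-10$. Let $c_\xi$ run straight from $-10$ to $e-7$, follow the ray to the circle of radius $|e-e'|/2$ about $e$, turn once around this circle, and return by the same path. This family satisfies (B).

\subsection{The case $\mf{s}_\alpha=\mf{su}(k+1,1)$}
Now $N_\alpha=\C^k\times\R$ is the Heisenberg group with
\[
(a,b)(a',b')=(a+a',\,b+b'+2\im(a\cdot\bar a')),
\]
and $\sigma=\sigma_+\sigma_-$, where $\sigma_\pm(a,b)=|a|^2\pm ib$. The two factors are exchanged by the automorphism $(a,b)\mapsto(\bar a,-b)$. So we may assume $X_j=\{\sigma_-=0\}$.

The functions $a$, $\bar a$, $\sigma_-$ on $N_\alpha$ extend to holomorphic coordinates $v$, $v'$, $\tau$ on $N_{\alpha,\C}$. For $\xi=(v,v',\tau)$ and $\eta=(a,b)\in N_\alpha$, the group law gives
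\begin{align*}
\sigma_-(\eta^{-1}\xi)&=\tau+|a|^2+ib-2\bar a\cdot v,\\
\sigma_+(\eta^{-1}\xi)&=2v\cdot v'-\tau+|a|^2-ib-2a\cdot v'.
\end{align*}
By the first formula, the points of $X_j$ with $v\cdot v'\neq0$ are transverse. This proves (A).

For (B), put $\zeta_1=v_1$ and $\zeta_2=-\tau$, and let $\zeta'$ consist of the other coordinates. Let $e_1$ be the first basis vector of $\C^k$. For $\xi\in\hat\K$, with $\rho^2=|\zeta_1|^2+\zeta_2$, we have
\begin{align*}
\sigma_-(\eta^{-1}\xi)&=|a-\zeta_1e_1|^2-\rho^2+i\bigl(b-2\im(\bar a_1\zeta_1)\bigr),\\
\sigma_+(\eta^{-1}\xi)&=\zeta_2+|a|^2-ib.
\end{align*}
The second expression vanishes only if $\zeta_2=0$ and $\eta=1$, and then the first one vanishes too. So we only have to avoid the zeros of $\sigma_-$.

On $\K$ we have $1\leq\rho^2\leq2$. The function $\eta\mapsto\sigma_-(\eta^{-1}\xi)$ maps the half-plane
\[
\{a=(\zeta_1+s)e_1,\ s>0,\ b\in\R\}
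\]
diffeomorphically onto $\{\re>-\rho^2\}$. Take the preimage of the circle of radius $1/2$ about $0$. Join its point with $\sigma_-=1/2$ to $\eta_0=(10e_1,0)$ by a straight segment. Along this segment $\re(a_1-\zeta_1)>\rho$, so $\re\sigma_->0$. These loops satisfy (B).

\subsection{The case $\mf{s}_\alpha=\mf{sl}(2,\R)$}
This case occurs only in higher rank. Choose $X_\alpha\in\mf{g}_\alpha\setminus\{0\}$, and identify $Y_\alpha$ with $\C\cup\{\infty\}$ by $t\mapsto\exp(tX_\alpha)o$. Write $p=p_\alpha$. Then $D\cap\Omega_\alpha=D_j\cap\Omega_\alpha=p^{-1}(\infty)$.

Let $k_\theta$ be a one-parameter subgroup of $G_\alpha$ which acts on $Y_\alpha$ as the rotation about $i$ through the angle $2\pi\theta$. Put $m=k_1$. It acts trivially on $Y_\alpha$, so it preserves $C$. Let $\W^\pm=\W(\{\pm\im p>0\})$. For $(g,z)\in\W^\pm$, the path $gk_\theta$, $0\leq\theta\leq1$, lies in $\W_z$. Parallel transport along it defines a $\Gamma$-invariant parallel section $\tau^\pm$ of $\Hom(\E,r_m^*\E)$ on the connected set $\W^\pm$.

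\begin{lem}
The sections $\tau^\pm$ extend to parallel isomorphisms $\E\to r_m^*\E$ on $\W$.
\end{lem}

\begin{proof}
By \eqref{star}, there is a simple root $\beta$ adjacent to $\alpha$. Choose $X_\beta\in\mf{g}_\beta$ and $X_{-\beta}\in\mf{g}_{-\beta}$ which are part of an $\mf{sl}_2$-triple. Then $[X_{-\beta},X_\alpha]=0$, and $[X_{-\beta},[X_\beta,X_\alpha]]$ is a nonzero multiple of $X_\alpha$.

Put $h_s=\exp sX_{-\beta}$ and $p'=p\circ h_1^{-1}$. The elements $h_s$ fix $Y_\alpha$ pointwise. At $o$ we have
\[
dp(X_\alpha)=dp'(X_\alpha)=1,\qquad dp([X_\beta,X_\alpha])=0\neq dp'([X_\beta,X_\alpha]).
\]
So $p$ and $p'$ are part of a coordinate system at $o$. Let $\Delta$ be a polydisc about $o$ in these coordinates, so small that $h_s^{-1}\Delta\subset C$ for $0\leq s\leq1$.

On $\W(\Delta\cap\{\im p'>0\})$ we define a parallel section by transporting $\tau^+(gh_1,z)$ back along the path $gh_s$. If $g^{-1}z$ is near $\exp(i\delta X_\alpha)o$ with $\delta>0$ small, this path stays in $\W^+$. So the new section equals $\tau^+$ there. Hence they are equal over the convex set $\Delta\cap\{\im p>0,\ \im p'>0\}$. We have thus extended $\tau^+$ over $\Delta\cap\{\max(\im p,\im p')>0\}$.

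Define a cup by
\[
p=\zeta_1+i(\zeta_2+\zeta_1^2),\qquad p'=-\zeta_1+i(\zeta_2+\zeta_1^2),
\]
with $\varepsilon$ small. On its wall,
\[
\max(\im p,\im p')=|\im\zeta_1|+\zeta_2+\re\zeta_1^2>0,
\]
and $\im p>0$ at its top. So Lemma \ref{hartogs} extends $\tau^+$ to $\W$. It extends $(\tau^+)^{-1}$ in the same way, and the two extensions are inverse to each other. For $\tau^-$ we use $-p$ and $-p'$.
\end{proof}

Put $T=(\tau^-)^{-1}\tau^+$. Let $z$ lie in an open orbit, and let $g_*^{-1}z\in D_j\cap\Omega_\alpha$. Put $g_0=g_*k_{1/2}^{-1}$, so that $p(g_0^{-1}z)=0$. Since $g\mapsto p(g^{-1}z)$ is a submersion, there is a path $g_s$, $|s|\leq\delta$, with $p(g_s^{-1}z)=is$.

Consider the rectangle $g_sk_\theta$, where $|s|\leq\delta$ and $0\leq\theta\leq1$. Its image in $Y_\alpha$ is $k_\theta^{-1}(is)$. This meets $\infty$ only at $(s,\theta)=(0,1/2)$, transversally, and with a sign which does not depend on $z$ or $g_*$. So the boundary of the rectangle is homotopic to a meridian at $g_*$.

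The transports along the sides $s=\pm\delta$ are $\tau^\pm$. The transports along the other two sides are intertwined by $\tau^+$, because $\tau^+$ is parallel on all of $\W$. Hence the monodromy is $T$. We take $T_j=T$ or $T^{-1}$, according to the sign. Since $\Omega_\alpha$ is dense in $D_j$, every meridian of $D_j$ is freely homotopic to one of the above. This completes the proof of Proposition \ref{central}.

\section{Construction of an action of $G$}\label{action}
In this section we prove Theorem \ref{main}. Let $(\E,\nabla)$ be given by Proposition \ref{extendbundle}, and the $T_j$ by Proposition \ref{central}.

\subsection{An algebraic vector bundle on $Y$}
A parallel endomorphism commutes with every monodromy. So the $T_j$ commute with each other on an open set, and hence everywhere.

A parallel function on $\W$ gives holomorphic functions on the sets $gC$. They agree on the open orbits by Lemma \ref{pione}. So they define a holomorphic function on $Y$, which is constant. In particular the characteristic polynomial of $T_j$ is constant, and $T_j$ is invertible. We can therefore choose a polynomial $\Lambda_j$ in $T_j$, with constant coefficients, such that
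\[
\exp(2\pi i\Lambda_j)=T_j.
\]

The line bundle $\mathcal{O}(D_j)$ on $Y$ is $G_\C$-homogeneous, since $G_\C$ is simply connected. Let $s_j$ be a section with divisor $D_j$. Then $\hat s_j(g,z)=(gs_j)(z)$ is a nowhere vanishing $G$-invariant section of the pullback of $\mathcal{O}(D_j)$ to $\W$. This pullback has a tautological flat $\D$-connection. Let $\omega_j$ be the logarithmic derivative of $\hat s_j$.

The form $\omega_j$ is a closed $1$-form along $\D$, and it is invariant under $G$. Its integral over a positive meridian of $D_k$ is $2\pi i\delta_{jk}$. It is also invariant under $r_m$ for $m\in M$, because $ms_j$ is a constant multiple of $s_j$. Put
\[
\nabla'=\nabla+\sum_j\omega_j\Lambda_j.
\]
This is a $\Gamma$-invariant flat $\D$-connection, and each $\Lambda_j$ is parallel for it.

\begin{prop}\label{descent}
There are a $\Gamma$-equivariant holomorphic vector bundle $E'$ on $Y$ and a $\Gamma$-equivariant isomorphism $(\E,\nabla')\simeq\mathrm{pr}_Y^*E'$ of flat bundles. Every $\nabla'$-parallel endomorphism of $\E$ comes from a holomorphic endomorphism of $E'$.
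\end{prop}

\begin{proof}
The monodromy of $\nabla'$ along a positive meridian of $D_j$ is $\exp(-2\pi i\Lambda_j)T_j=1$. By Lemma \ref{pione}, all loops in $\W_z$ have trivial monodromy when $z$ lies in an open orbit. The same holds for all $z$ by continuity, since a loop in $\W_z$ also lies in $\W_{z'}$ for $z'$ near $z$.

Let $E'_g$ be the holomorphic bundle $(\E,\nabla')|_{\{g\}\times gC}$. By Lemma \ref{connected}, parallel transport from $g$ to $g'$ gives a well defined holomorphic isomorphism $E'_g\to E'_{g'}$ over $(gC\cap g'C)\setminus Y_0$. It extends across $Y_0$. The extensions satisfy the cocycle identity by continuity. The sets $gC$ cover $Y$, so the $E'_g$ glue to a bundle $E'$. For $g'$ near $g$ the gluing is the transport along a short path, so $\mathrm{pr}_Y^*E'\simeq(\E,\nabla')$. The construction is $\Gamma$-equivariant.

A parallel endomorphism gives endomorphisms of the $E'_g$. They match outside $Y_0$, and hence everywhere.
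\end{proof}

In particular each $\Lambda_j$ is a $\Gamma$-invariant holomorphic endomorphism of $E'$.

We need some more endomorphisms in order to recover $E$, because $\W_x$ may be disconnected for $x\in S$. If $x=\hat xo$ with $\hat x\in G$, then
\[
\W_x=(\hat xN^-AN)M.
\]
So $M$ permutes the components of $\W_x$ transitively.

For $m\in M$, both $\E$ and $r_m^*\E$ restrict to $\mathrm{pr}_S^*E$ on $\W_\R$. By Lemma \ref{extendsection}, this identification extends to a $\Gamma$-invariant $\nabla$-parallel homomorphism $\iota_m\colon\E\to r_m^*\E$. The map $r_m$ sends positive meridians of $D_j$ to positive meridians of $D_j$. So $\iota_m$ intertwines $T_j$ with $r_m^*T_j$, and hence $\Lambda_j$ with $r_m^*\Lambda_j$. As $r_m^*\omega_j=\omega_j$, the homomorphism $\iota_m$ is also parallel for $\nabla'$. Since $\mathrm{pr}_Y\circ r_m=\mathrm{pr}_Y$, Proposition \ref{descent} turns $\iota_m$ into a $\Gamma$-invariant holomorphic endomorphism of $E'$.

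\subsection{Proof of Theorem \ref{main}}
By GAGA \cite{Se}, the bundle $E'$ and the homomorphisms between its translates are algebraic.

Let $F_1$, $F_2$ be vector bundles on $G_\C\times Y$. The homomorphisms $F_1|_{\{g\}\times Y}\to F_2|_{\{g\}\times Y}$ are represented by a scheme of finite type over $G_\C$ \cite[Theorem 5.8]{Ni}. The isomorphisms form an open subscheme. Apply this to the pullbacks of $E'$ by the projection and by the action. It follows that the automorphisms of $E'$ which cover elements of $G_\C$ form an algebraic group, acting algebraically on $E'$.

Let $\mathbf{G}$ be its closed subgroup consisting of the elements which commute with all the $\Lambda_j$ and all the $\iota_m$. Let $R$ be the commutant of the same endomorphisms in the finite dimensional algebra $H^0(Y,\End E')$. The kernel of $\mathbf{G}\to G_\C$ is $R^\times$, and $R$ is stable under conjugation by $\mathbf{G}$.

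The action of $\Gamma$ on $E'$ takes values in $\mathbf{G}$. So the image of $\mathbf{G}\to G_\C$ is an algebraic subgroup containing the image of $\Gamma$. By Borel's density theorem it is $G_\C$. By Levi's theorem the surjection splits on Lie algebras, and the splitting integrates because $G_\C$ is simply connected. Hence
\[
\mathbf{G}=R^\times\rtimes G_\C,
\]
and each $\gamma\in\Gamma$ acts on $E'$ as $u(\gamma)\circ\gamma_G$ with $u(\gamma)\in R^\times$.

Now $G$ acts on $\E=\mathrm{pr}_Y^*E'$, covering $h(g,z)=(hg,hz)$, and $R$ acts by endomorphisms. These operations commute with $\nabla'$, $\Lambda_j$ and $\iota_m$, and $G$ preserves $\omega_j$. So they commute with $\nabla=\nabla'-\sum_j\omega_j\Lambda_j$.

Restrict them to $\W_\R$. There each operation is a smooth family of linear maps $E_x\to E_{hx}$ depending on $(g,x)$, with $h=1$ for elements of $R$. It is locally constant in $g$ because it commutes with $\nabla$. It is invariant under $g\mapsto gm$ because it commutes with $\iota_m$. So it does not depend on $g\in\W_x$.

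We obtain a $C^\infty$ action of $G$ on $E$ and a $G$-equivariant algebra homomorphism $R\to C^\infty(S,\End E)$. The given action of $\gamma$ on $E$ is $u(\gamma)\circ\gamma_G$. Replacing $R$ by its image finishes the proof. \qed

\section{Composition factors and other structure groups}\label{consequences}
\subsection{Proof of Theorem \ref{factors}}
Apply Theorem \ref{main}, and let $J$ be the radical of $R$. The subspaces $J^kE_x$ form a $G$-invariant family, so they form a subbundle. It is also invariant under $R$, and hence under $\Gamma$. Passing to the successive quotients, we may assume that $R$ is semisimple.

Every derivation of a semisimple algebra is inner, and $G$ is semisimple and simply connected. So there is a homomorphism $\epsilon\colon G\to R^\times$ such that $G$ acts on $R$ by conjugation by $\epsilon$. Then $g_*=\epsilon(g)^{-1}g_G$ is an action of $G$ on $E$ which commutes with $R$.

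An element $\gamma\in\Gamma$ acts as $\chi(\gamma)\gamma_*$, where $\chi(\gamma)=u(\gamma)\epsilon(\gamma)$. It follows that $\chi\colon\Gamma\to R^\times$ is a homomorphism. Thus $E_o$ is a representation of $\Gamma\times P$, and $E\simeq G\times_PE_o$. The composition factors of $E_o$ are of the form $V\otimes W$ with $V$ and $W$ irreducible. A composition series gives the required filtration. \qed

\subsection{Sections with finite dimensional span}
The next lemma does not need \eqref{star}.

\begin{lem}\label{finite}
Let $U_0$ be a finite dimensional $\Gamma$-invariant space of smooth sections of a homogeneous bundle $G\times_PW$. Then $U_0$ is contained in a finite dimensional $G$-invariant space.
\end{lem}

\begin{proof}
Regard sections as functions $f\colon G\to W$ with $f(gp)=p^{-1}f(g)$. They are determined by their restrictions to $N$. Put $a_t=\exp tH_0$, and fix $g\in G$ and $f_0\in U_0$. Let $f=gf_0$.

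By cocompactness, $a_t^{-1}g=c_t\gamma_t$, where $c_t$ lies in a fixed compact set and $\gamma_t\in\Gamma$. The word length of $\gamma_t$ is at most $L_0t+O(1)$, with $L_0$ independent of $g$. Since $U_0$ is finite dimensional, we get
\[
\|a_t^{-1}f\|_{C^k}=O(e^{Lt})
\]
for every $k$, with $L$ independent of $k$, $g$ and $f_0$.

For $x\in N$ we have $(a_t^{-1}f)(x)=a_t^{-1}f(a_txa_t^{-1})$. Conjugation by $a_t$ expands every coordinate of $N$ by at least $e^t$. So at any fixed point of $N$, the derivatives of $f$ of order $k$ are $O(e^{(L+L'-k)t})$, where $L'$ depends only on $W$. They vanish for $k>L+L'$. Hence all the $gf_0$ restrict to polynomials of bounded degree on $N$.
\end{proof}

\subsection{Proof of Theorem \ref{principal}}
We may assume $P\subset Q$. Embed $H$ as a Zariski closed subgroup of $\GL(k,\C)$, regarded as a real algebraic group. Let $E$ be the pullback of $\mathcal{B}\times_H\C^k$ to $S$. Theorem \ref{main} gives an action of $R^\times\rtimes G$ on $E$.

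By Chevalley's theorem, $H$ is the stabilizer of a line in a real rational representation of $\GL(k,\C)$. Let $E_1$ be the bundle associated with $E$ by the complexification of this representation. Then $\mathcal{B}$ defines a line subbundle $\ell_1\subset E_1$. An automorphism of $E$ preserves the reduction to $H$ if and only if it preserves $\ell_1$.

Let $\mathcal{J}\subset J^1E$ be the subbundle of $1$-jets of sections pulled back from $G/Q$, and let $l$ be its rank. The fibres of $S\to G/Q$ are connected. So an automorphism of $E$ which covers an element of $G$ and preserves $\mathcal{J}$ descends to $G/Q$. Put
\[
E_2=E_1\otimes\textstyle\bigwedge^lJ^1E,\qquad\ell=\ell_1\otimes\bigwedge^l\mathcal{J}.
\]
Let $\mathcal{G}$ be the stabilizer of $\ell$ in $R^\times\rtimes G$. It is a closed subgroup, it contains $\Gamma$, and it acts smoothly on $\mathcal{B}$. It remains to show that it maps onto $G$.

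Apply Theorem \ref{main} to the $\Gamma$-bundle $\ell$. A finite dimensional unital subalgebra of $C^\infty(S,\C)$ consists of constants. So $\ell$ is a homogeneous line bundle $L$ twisted by a character of $\Gamma$. The inclusion $\ell\subset E_2$ is then a section $s$ of $L^*\otimes E_2$ such that $\C s$ is invariant under $\Gamma\subset R^\times\rtimes G$.

The action of $u\in R^\times$ on $E_2$ is a polynomial of bounded degree in the real coordinates of $u$ and $u^{-1}$. So the span $U_0$ of $R^\times s$ is finite dimensional. It is invariant under $\gamma_G=u(\gamma)^{-1}\gamma$ for all $\gamma\in\Gamma$. By Lemma \ref{finite}, the span $U$ of $GU_0$ is finite dimensional. The group $R^\times$ acts on $U$ by a real rational representation, and $G$ acts on $U$ through $G_\C$.

Consider the subgroup
\[
G_0=\{g\in G\mid gs\in\C^\times R^\times s\}.
\]
It contains $\Gamma$, and it is the preimage of a semialgebraic subgroup of the image of $G$ in $G_\C$. A semialgebraic set has the same dimension as its Zariski closure. So Borel's density theorem shows that $G_0$ is open, and hence $G_0=G$. If $gs=cus$ with $c\in\C^\times$ and $u\in R^\times$, then $u^{-1}g\in\mathcal{G}$. Therefore $\mathcal{G}\to G$ is surjective. \qed

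\section{Application: flat partial connections along $\F$}\label{application}
Let $X$ be a symmetric space of negative curvature, and $G$ be the universal cover of the identity component of its isometry group. Let $\Sigma$ be the quotient of $X$ by a torsion free cocompact lattice of this identity component, and let $\Gamma\subset G$ be the preimage of that lattice.

We have $T^1\Sigma=\Gamma\backslash G/M$. The leaves of the lift of $\F$ are the fibres of $G/M\to S$, which are contractible. By taking parallel sections along them, a vector bundle on $T^1\Sigma$ with a flat partial connection along $\F$ becomes a $\Gamma$-bundle. Under this correspondence, parallel subbundles become $\Gamma$-invariant subbundles.

\subsection{Dimension at least three}
On an irreducible representation $W$ of $P$, the group $N^-$ acts trivially and $A$ acts by a character. So Theorem \ref{factors} gives the following.

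\begin{cor}
Let $\dim\Sigma\geq3$. Every $C^\infty$ vector bundle on $T^1\Sigma$ with a flat partial connection along $\F$ has a filtration by parallel subbundles whose successive quotients are of the form
\[
\Gamma\backslash\bigl(G\times(V\otimes W)\bigr)/M.
\]
Here $V$ is an irreducible representation of $\Gamma$, $W$ is an irreducible representation of $MA$, and the parallel sections are the functions $f\colon G\to V\otimes W$ with $f(gp)=p^{-1}f(g)$ for $p\in P$. If the bundle has a parallel Hermitian metric, it is the direct sum of these quotients.
\end{cor}

The last assertion follows by taking orthogonal complements.

\subsection{Hyperbolic surfaces}
\begin{prop}
For every closed orientable hyperbolic surface $\Sigma$, there is a $\Gamma$-bundle of rank two for which the conclusion of Theorem \ref{main} is false.
\end{prop}

\begin{proof}
Following \cite{MT}, we take $P$ upper triangular. Put $H_1=\mathrm{diag}(1/2,-1/2)$. Choose an eigenvalue $\nu>1/4$ of the Laplacian of $\Sigma$, and put $s=(1+\sqrt{1-4\nu})/2$. This number is not real.

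Maruhashi and Tsutaya \cite{MT} prove that the dimension of $H^1(\F;\C_\lambda)$ for $\lambda=s/\sqrt2$ is the multiplicity of $\nu$. In their normalization $H_1$ acts on $\C_\lambda$ by $s$. A nonzero class gives a nonsplit extension of flat partial connections. So we get a nonsplit extension
\[
0\to L\xrightarrow{\ i\ }E\xrightarrow{\ \varpi\ }\C\to0
\]
of $\Gamma$-bundles, where $L=G\times_P\C_\lambda$.

For any representation $W$ of $P$, the operator $\exp(4\pi iH_1)$ on $W$ commutes with $P$. It therefore defines a $G$-invariant automorphism $T$ of $G\times_PW$, compatible with tensor products and duals. The same operator is the identity on every finite dimensional representation of $G$. Evaluation at $o$ is $P$-equivariant. Hence $T$ fixes every section which lies in a finite dimensional $G$-invariant space.

Suppose that the conclusion of Theorem \ref{main} holds for $E$. Then $T$ commutes with $R$, and hence with $\Gamma$. The spaces $Ri$ and $\varpi R$ are finite dimensional and invariant under all $\gamma_G$. By Lemma \ref{finite}, the maps $i$ and $\varpi$ commute with $T$. So $T$ acts on $L$ by $e^{4\pi is}\neq1$ and on the quotient by $1$. Then $\ker(T-1)$ is a $\Gamma$-invariant complement to $L$, which is a contradiction.
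\end{proof}

\end{document}
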